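\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[T1]{fontenc}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\res}{res}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\mf}{\mathfrak{m}}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem*{remark*}{Remark}

\begin{document}

\title[Cyclic Extensions with a Finite Norm Group]
{Classification of Cyclic Extensions with a Finite Norm Group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Min\'a\v{c} and Swallow realized all Galois modules
$K^\times/K^{\times p}$ of cyclic extensions $K/F$ of degree $p$ by
means of valued fields and free pro-$p$ products. We prove a converse.
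If $N(K^\times)/F^{\times p}$ is finite, then finitely many valuations,
together with the orderings, account for this finiteness. If moreover
all orderings of $F$ extend to $K$, then the maximal pro-$p$ Galois group
of $F$ is built from explicit pieces by free products and tame inertia
groups. The group $F^\times/F^{\times p}$ may be infinite. The result is
a common generalization of the construction of valuations from rigid
elements and of the recently proved Elementary Type Conjecture. As an
application, we show that a finitely generated normal subgroup of an
absolute Galois group forces a henselian valuation if, for some prime $p$
other than the characteristic, $p$ divides its order and $p^\infty$
divides its index.
\end{abstract}

\maketitle

Fix a prime $p$ and a field $F$ containing a primitive $p$th root of
unity $\xi_p$. Let $K=F(\sqrt[p]{a})$ have degree $p$ over $F$, with norm
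map $N$. Min\'a\v{c} and Swallow \cite{MS1} described the Galois module
$J=K^\times/K^{\times p}$ in terms of
\[
 d=\dim_{\Fp}F^\times/N(K^\times),\qquad
 e=\dim_{\Fp}N(K^\times)/F^{\times p},
\]
and a third invariant $\Upsilon\in\{0,1\}$. The number of nontrivial
indecomposable summands of $J$ is $e-\Upsilon$. In \cite{MS2} they
realized every admissible triple $(d,e,\Upsilon)$, using fields whose
Galois groups are free products of Galois groups of power series fields.

The purpose of studying $J$ is to understand the maximal pro-$p$ Galois
group $G_F(p)$, so one would like to know whether the valuations and free
products in this construction are forced. We show that they are whenever
$e$ is finite, whatever the cardinal $d$ may be.

Write $e(F,a)$ for $e$. When $a\in F^{\times p}$, put
$e(F,a)=\dim_{\Fp}F^\times/F^{\times p}$. A valuation $v$, with value
group $\Gamma_v$ and residue field $\kappa_v$, is \emph{tame} if
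$\kappa_v$ has characteristic different from $p$. We say that $a$ is
\emph{ramified} at a tame valuation $v$ if $v(a)\notin p\Gamma_v$.
Otherwise $a$ has a residue $\bar a\in\kappa_v^\times$, defined modulo
$p$th powers, and $a$ is \emph{split} or \emph{inert} according as $\bar
a$ is a $p$th power or not. A \emph{locality} is an archimedean absolute
value, a valuation of rank one, or a nontrivial tame valuation. The field
$F_v$ is the henselization of $F$ at a valuation $v$; for archimedean $v$
it is the algebraic closure of $F$ in its completion.

We call a pair $(F,a)$ \emph{elementary} if it is obtained by finitely
many applications of the following rules. The pair is elementary if:
\begin{enumerate}
\item[(E1)] $F$ is real closed, or $F$ is henselian for a discrete
valuation with finite residue field of characteristic $p$;
\item[(E2)] $a$ is ramified at a tame $p$-henselian valuation of $F$;
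\item[(E3)] $a$ is inert or split at a tame $p$-henselian valuation $v$
of $F$, the pair $(\kappa_v,\bar a)$ is elementary, and
$\Gamma_v/p\Gamma_v$ is finite in the split case; or
\item[(E4)] there are pairwise independent localities $v_1,\dots,v_r$
($r\ge0$) such that each $(F_{v_i},a)$ is elementary and
\[
 G_F(p)=G_{F_{v_1}}(p)\star\dots\star G_{F_{v_r}}(p)\star\Phi
\]
is the free pro-$p$ product of their decomposition groups and a free
pro-$p$ group $\Phi$ of finite rank.
\end{enumerate}
In (E2) and (E3) one has $G_F(p)\cong\Z_p^I\rtimes G_{\kappa_v}(p)$, where
$|I|=\dim_{\Fp}\Gamma_v/p\Gamma_v$. In (E2) the residue field is
unrestricted.

\begin{theorem}\label{th:main}
Let $a\in F^\times$ be positive at every ordering of $F$. Then $e(F,a)$
is finite if and only if $(F,a)$ is elementary.
\end{theorem}

The hypothesis on orderings is empty if $p>2$ or if $F$ is not formally
real. Without it all real pythagorean fields would enter, since they have
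$e(F,-1)=0$. The next theorem has no such hypothesis.

Let $S$ be a finite set of tame valuations at which $a$ is not split. Let
$H_S\subset F^\times/F^{\times p}$ consist of the classes of those $x$
such that
\begin{itemize}
\item $x\in F_v^{\times p}$ for each $v\in S$ at which $a$ is ramified;
\item $v(x)\in p\Gamma_v$ for each $v\in S$ at which $a$ is inert; and
\item $x$ is positive at each ordering at which $a$ is negative.
\end{itemize}

\begin{theorem}\label{th:val}
Let $a\notin F^{\times p}$. Then $e(F,a)$ is finite if and only if $H_S$
is finite for some such $S$. In that case one can take $|S|\le e(F,a)$.
\end{theorem}

\begin{corollary}\label{co:group}
Suppose that every ordering of $F$ extends to $K$ and that $J$ has only
finitely many nontrivial indecomposable summands. Then $G_F(p)$ is a
nontrivial free product, or has a nontrivial abelian closed normal
subgroup, or is isomorphic to $G_E(p)$ for a finite extension $E$ of
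$\Q_p(\xi_p)$.
\end{corollary}

\begin{corollary}\label{co:d}
Suppose that $e$ is finite and $d$ is infinite. Then infinitely many
orderings of $F$ fail to extend to $K$, or there is a tame valuation $v$,
at which $a$ is not split, with $F_v^\times/F_v^{\times p}$ infinite.
\end{corollary}

The classification also restricts the normal subgroups of Galois groups.
For abelian normal subgroups such restrictions are known from
\cite{EK,K2}. Below, ``finest'' means having minimal valuation ring, and
the trivial valuation is allowed.

\begin{theorem}\label{th:normal}
\begin{enumerate}
\item Let $v$ be a finest tame $p$-henselian valuation of $F$. Then every
finitely generated closed normal subgroup of $G_F(p)$ has trivial or open
image in $G_{\kappa_v}(p)$.
\item Let $L$ be any field of characteristic not $p$, and let $M$ be a
finitely generated closed normal subgroup of its absolute Galois group
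$G_L$. If $p$ divides $|M|$ and $p^\infty$ divides $(G_L:M)$, then $L$
has a tame henselian valuation whose value group is not $p$-divisible.
\end{enumerate}
\end{theorem}

Earlier work treats the cases where $e$ is very small or $d$ is finite.
The case $e=1$ is the theory of rigid elements, developed by Ware
\cite{W}, Arason, Elman and Jacob \cite{AEJ}, Hwang and Jacob \cite{HwJ},
and Koenigsmann \cite{K1}. For $p=2$ and $e=2$, Carson and Marshall
\cite{CM} and Cordes \cite{C} obtained decompositions of abstract Witt
rings under further hypotheses. When $d$ and $e$ are both finite, $G_F(p)$
is finitely generated, and Theorem~\ref{th:main} amounts to the arithmetic
form of Efrat's Elementary Type Conjecture \cite{E}. That case is a
theorem of Pstr\k{a}gowski \cite{P}, and we claim no novelty for it.

\section{Notation and Strategy}\label{se:notation}

For a field $L$ put $V_L=L^\times/L^{\times p}$, and let $k_nL$ be the
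$n$th Milnor $K$-group modulo $p$. For subgroups $A,B\subset L^\times$,
the subgroup of $k_2L$ generated by the symbols $\{x,y\}$ with $x\in A$,
$y\in B$ is written $\{A,B\}$. Cohomology has coefficients in $\Fp$. We
put
\[
 \Nc(F,a)=\{x\in V_F\mid \{a,x\}=0\}.
\]
This is the group of classes of norms from $F(\sqrt[p]{a})$, and its
dimension is $e(F,a)$. It lies in the group $V_F^+$ of classes which are
positive at every ordering at which $a$ is negative. The Steinberg
relation gives
\begin{equation}\label{eq:st}
 \Bigl\{\frac{1-s}{1-st},\ \frac{s(1-t)}{1-st}\Bigr\}=0
 \qquad(s\ne0;\ s,t,st\ne1).
\end{equation}

A tame valuation $v$ of $F$, with maximal ideal $\mf_v$, is $p$-henselian
exactly when $1+\mf_v\subset F^{\times p}$. In that case $G_F(p)\to
G_{\kappa_v}(p)$ is onto, with kernel the inertia group
$I_v\cong\Hom(\Gamma_v,\Z_p)$. The intersection of a chain of tame
valuation rings is a tame valuation ring whose maximal ideal is the union
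of the maximal ideals. Hence finest tame $p$-henselian valuations exist.
The residue field of such a valuation has no nontrivial tame
$p$-henselian valuation. See \cite{EP} for valuation theory.

A \emph{V-topology} is a nondiscrete Hausdorff field topology in which
every neighbourhood $U$ of $0$ admits a neighbourhood $U'$ such that
$xy\in U'$ implies $x\in U$ or $y\in U$. Localities are
\emph{independent} if their topologies differ. We use the following
published results.
\begin{enumerate}
\item[(F1)] The V-topologies are the topologies of nontrivial valuations
and of archimedean absolute values \cite[Theorem~B.1]{EP}. If
$\tau_1,\dots,\tau_s$ are distinct V-topologies and $U_i$ is nonempty and
$\tau_i$-open, then $\bigcap U_i\neq\emptyset$ \cite[Theorem~4.1]{PZ}.
\item[(F2)] $H^2(G_F(p))\cong k_2F$ \cite{MeS}. A homomorphism of pro-$p$
groups which is bijective on $H^1$ and injective on $H^2$ is an
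isomorphism. In positive degrees, the cohomology of a free product is the
direct sum of the cohomologies of the factors
\cite[(1.6.15), (4.1.4)]{NSW}.
\item[(F3)] Let $p=2$. The sequence
\[
 k_nF\xrightarrow{\res}k_nK\xrightarrow{N}k_nF
 \xrightarrow{\{a\}\cdot}k_{n+1}F
\]
is exact \cite{V}, and $k_nK=k_1K\cdot\res k_{n-1}F$ \cite{BT}. An element
of $k_nF$ which vanishes over every real closure of $F$ is killed by a
power of $\{-1\}$ \cite[Satz~3]{A}.
\end{enumerate}

The difficulty is that $V_F$ is infinite, and $k_2F$ has no evident
quotient on which the symbol has finite rank. We therefore pass to $K$.
If $e$ is finite, then the image of $V_F$ has finite codimension in $V_K$,
and the symbol $N\{x,y\}$ vanishes when $x$ and $y$ both lie in this
image. Thus \emph{every} linear form on $k_2F$ gives a symbol of finite
rank on $K$. We show that a single finite set of V-topologies, and a
single neighbourhood of $1$, control all of these infinitely many symbols
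(Proposition~\ref{pr:uniform}). Hilbert's Theorem 90 brings this
information back to $F$ as a local-global principle
(Proposition~\ref{pr:lg}). The theorems then follow by induction on $e$.

\section{Lemmas}

\subsection{Symbols of finite rank}\

The first proposition is a variant of \cite[Theorem~2.1]{P}, which is
stated for indecomposable direct summands of Milnor $K$-theory. We need
arbitrary symbols of finite rank, so we give a proof. Step~1 is Turnwald's
argument \cite{T}, which is also used in \cite{P}. The computation in
Step~3 is that of \cite[Lemma~2.9]{P}. Step~4 is in the spirit of
Johnson's work on multi-valuation rings \cite{J}. The join of the empty
family of topologies is the indiscrete topology.

\begin{proposition}\label{pr:rank}
Let $L$ be a field and $\chi$ a homomorphism of $L^\times$ onto a finite
$\Fp$-vector space $X$. Suppose that $X$ carries a nondegenerate bilinear
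map $\omega$, with values in some vector space, such that
$\omega(\chi(x),\chi(1-x))=0$ for all $x\ne0,1$. Then $\ker\chi$ is open
in the join of finitely many V-topologies on $L$.
\end{proposition}

\begin{proof}
Assume that $n=\dim X>0$. Then $L$ is infinite, because $K_2$ of a finite
field is zero.

\emph{Step 1: remote elements.} Let $Y\subset L$ be finite and contain $0$
and $1$. Choose $t_1,\dots,t_m\in L$ with no nonempty subsum equal to
zero. Colour $(y_i)\in Y^m$ by $\chi(\sum t_iy_i)$, with an extra colour
when the sum is $0$. For large $m$, the Hales--Jewett theorem \cite{HJ}
gives $b\in L$ and $c\in L^\times$ such that the elements $b+cy$, $y\in
Y$, all have the same colour. It is not the extra colour. So $z=-b/c$
satisfies $z\notin Y$ and $\chi(z-y)=\chi(z)$ for all $y\in Y$.

By compactness, $(L,\chi)$ has an elementary extension $(L^*,\chi)$, with
the same target $X$, in which
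\[
 Z=\{z\in L^*\setminus L\mid \chi(z-y)=\chi(z)\text{ for all }y\in L\}
\]
is nonempty. The set $Z$ is stable under $z\mapsto cz-y$ for $c\in
L^\times$ and $y\in L$.

\emph{Step 2: a ring.} Put
\[
 R=\{w\in L^*\setminus Z\mid \chi(z-w)=\chi(z)\text{ for all }z\in Z\}.
\]
Then $L\subset R$ and $LR\subset R$. Let $0\ne w\in R$, $z\in Z$ and $y\in
L$. The elements $(z-y)-w$ and $(z-yw)/w$ are nonzero, and their images
under $\chi$ do not depend on $y$. Hence $z-w\in Z$ and $z/w\in Z$. For
$w'\in R$ it follows that $(z-w)-w'$ and $w(z/w-w')$ are nonzero with
image $\chi(z)$. Thus $w+w'$ and $ww'$ lie in $R$. So $R$ is a proper
subring of $L^*$, and
\begin{equation}\label{eq:open}
 1+z^{-1}R\subset\ker\chi\qquad(z\in Z).
\end{equation}

\emph{Step 3: the ring is large.} Call $w\in L^*\setminus L$ \emph{full}
if the differences $\chi(w-y)-\chi(w-y')$, with $y,y'\in L$, span $X$. A
full element $w$ is not in $Z$. For $z\in Z$ and $y\in L$, the Steinberg
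relation for $(z-w)/(z-y)$ gives
\[
 \omega\bigl(\chi(z-w)-\chi(z),\ \chi(w-y)-\chi(z)\bigr)=0.
\]
Subtracting these relations for different $y$ and using nondegeneracy, we
get $\chi(z-w)=\chi(z)$. Thus full elements lie in $R$.

We claim that for each $w\in L^*\setminus L$, the element $1/(w-y)$ is
full for all but at most $n$ values $y\in L$. Suppose that
$y_0,\dots,y_n$ are distinct exceptions. For each $j$ there is a nonzero
linear form $\psi_j$ on $X$ such that $\psi_j\chi(1/(w-y_j)-s)$ is
independent of $s\in L$. Since
\[
 \frac1{w-y_j}-\frac1{y-y_j}=\frac{y-w}{(w-y_j)(y-y_j)},
\]
the difference $\psi_j\chi(y-w)-\psi_j\chi(y-y_j)$ is constant for $y\in
L\setminus\{y_j\}$. Take a linear relation $\sum c_j\psi_j=0$, say with
$c_0\ne0$. Then $\sum c_j\psi_j\chi(y-y_j)$ is constant on
$L\setminus\{y_0,\dots,y_n\}$, and hence on
$L^*\setminus\{y_0,\dots,y_n\}$. Substitute $y=y_0+c/z$, with $z\in Z$
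fixed and $c\in L^\times$. For $j\neq0$ we have
$\chi(y-y_j)=\chi(y_0-y_j)$ by \eqref{eq:open}. Therefore $\psi_0\chi(c)$
is independent of $c$, which contradicts $\psi_0\neq0$.

\emph{Step 4: valuations on $L^*$.} Let $\mf$ be a maximal ideal of $R$
and let $w\in L^*\setminus L$. Choose $y\in L$ with $u=1/(w-y)\in R$. If
$u\notin\mf$ then $w\in R_\mf$, and if $u\in\mf$ then $1/w=u/(1+yu)\in
R_\mf$. So $R_\mf$ is a valuation ring of $L^*$. It is nontrivial because
$R\ne L^*$.

The ring $R$ has at most $n$ maximal ideals. Indeed, given distinct
$\mf_0,\dots,\mf_n$, choose distinct $y_j\in L$ and $w\in R$ with $w\equiv
y_j \bmod \mf_j$. Then $w\notin L$ and no $1/(w-y_j)$ lies in $R$,
contrary to Step~3. Thus $R=\bigcap R_\mf$ is open in the join of finitely
many distinct valuation topologies $\tau_1,\dots,\tau_s$. By
\eqref{eq:open}, so is $\ker\chi$.

\emph{Step 5: descent to $L$.} By (F1), the group $L^{*\times}$ is dense
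in $\prod_i(L^{*\times},\tau_i)$. So $\chi$ extends continuously to this
product, and $\chi=\sum\chi_i$ with $\chi_i:L^{*\times}\to X$ a
$\tau_i$-continuous homomorphism. Let $X_i$ be the image of $\chi_i$. Each
element of $X_i$ has arbitrarily $\tau_i$-small preimages, since we may
multiply by $p$th powers.

Let $i\ne j$. By (F1) we can choose $x$ so that $x$ is $\tau_i$-small with
$\chi_i(x)$ prescribed, $1-x$ is $\tau_j$-small with $\chi_j(1-x)$
prescribed, and in each other topology $x$ is close to a small nonzero
$p$th power. Then $\chi(x)=\chi_i(x)$ and $\chi(1-x)=\chi_j(1-x)$. Hence
$\omega(X_i,X_j)=0$. By nondegeneracy $X=\bigoplus X_i$. So $\chi_i$ is
$\chi$ followed by a projection, and is therefore definable.

Discard the $i$ with $X_i=0$. For the others, choose $s_i\in L^\times$
with $\chi_i(s_i)\ne0$, and put
\[
 B_i=\{x\mid 1+x\in\ker\chi_i\text{ and }1+s_ix\in\ker\chi_i\}.
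\]
This is a $\tau_i$-neighbourhood of $0$. It is $\tau_i$-bounded, because
$\chi_i(1+s_ix)-\chi_i(1+x)=\chi_i(s_i)$ when $1/x$ is small. So the sets
$cB_i$, $c\neq0$, form a basis of neighbourhoods of $0$ for a V-topology.
This last statement is first order, so it also holds in $L$. Finally,
$1+\bigcap B_i\subset\ker\chi$.
\end{proof}

In the next proposition the symbol with values in $k_2L/\{A,A\}$ may have
infinite rank.

\begin{proposition}\label{pr:uniform}
Let $L$ be a field and $A\supset L^{\times p}$ a subgroup of finite index
in $L^\times$. Then there are finitely many V-topologies on $L$ and a
neighbourhood $U\subset L^\times$ of $1$ in their join such that
$\{U,L^\times\}\subset\{A,A\}$.
\end{proposition}

\begin{proof}
We compute in $C=k_2L/\{A,A\}$. For a finite set $\Lambda$ of linear forms
on $C$, let $T_\Lambda$ be the group of $x$ such that $\lambda\{x,y\}=0$
for all $\lambda\in\Lambda$ and $y\in L^\times$. For $x\in A$ it suffices
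to test coset representatives $y$ of $A$. Hence $T_\Lambda$ has finite
index.

Choose $\Lambda$ so that $A'=AT_\Lambda$ is as small as possible. For
every linear form $\lambda$ we then have
$A'=AT_{\Lambda\cup\{\lambda\}}$, so $\lambda$ vanishes on $\{A',A'\}$.
Thus $\{A',A'\}=0$ in $C$. By Proposition~\ref{pr:rank}, applied to
$X=L^\times/T_\Lambda$, the group $A'$ is open in the join of finitely
many V-topologies. If there are none, then $A'=L^\times$ and we are done.

Otherwise choose representatives $s_1,\dots,s_m$ of $L^\times/A'$. After
multiplying them by small $p$th powers, we have $1-s_j\in A'$ for all $j$.
Let $U$ consist of the elements $1-x\in A'$ such that $1-x/s_j\in A'$ for
all $j$. For $1-x\in U$, apply \eqref{eq:st} with $s=s_j$ and $t=x/s_j$.
Since $\{A',A'\}=0$ and $\{1-s_j,s_j\}=0$, we get $\{1-x,s_j\}=0$ in $C$.
Also $\{1-x,A'\}=0$, and hence $\{1-x,L^\times\}=0$ in $C$.
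\end{proof}

\subsection{Henselian fields}\

For a tame valuation $v$, the map $V_F\to V_{F_v}$ is onto, and its kernel
is the image of $1+\mf_v$.

\begin{lemma}\label{le:tame}
Let $v$ be a tame $p$-henselian valuation of $F$. There is an exact
sequence $0\to V_{\kappa_v}\to V_F\to\Gamma_v/p\Gamma_v\to0$. If $a$ is
ramified, then $\Nc(F,a)$ is generated by $-a$. If $a$ is inert, then
$\Nc(F,a)=\Nc(\kappa_v,\bar a)$.
\end{lemma}

\begin{proof}
The sequence is exact because principal units are $p$th powers. In both
cases $v$ extends uniquely to $K$, so norms of principal units are
principal units. In the ramified case $K^\times$ is generated by
$F^\times$, $\sqrt[p]{a}$ and principal units. In the inert case it is
generated by $F^\times$ and units, and the norm of a unit reduces to the
norm of its residue.
\end{proof}

\begin{lemma}\label{le:wild}
Let $F$ be henselian for a valuation $v$ of rank one and residue
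characteristic $p$, and let $e(F,a)$ be finite. Then $v$ is discrete with
finite residue field, or $G_F(p)$ is free of finite rank. In both cases
$V_F$ is finite.
\end{lemma}

\begin{proof}
Embed $\Gamma_v$ in $\R$. Put $c=p\,v(p)/(p-1)$, and for $\gamma>0$ put
$U^\gamma=\{x\mid v(x-1)\ge\gamma\}$. By Hensel's lemma, $U^\gamma\subset
F^{\times p}$ for $\gamma>c$. If $1+z=(1+t)^p$ and $0<v(z)<c$, the
binomial formula gives
\begin{equation}\label{eq:pth}
 v(z)=p\,v(t),\qquad z\in t^p\,U^{(1-1/p)(c-v(z))}.
\end{equation}
From \eqref{eq:st} we have $\{1-s,1-t\}\in\{1-st,F^\times\}$, and so
\begin{equation}\label{eq:levels}
 \{U^\gamma,U^\delta\}\subset\{U^{\gamma+\delta},F^\times\}.
\end{equation}
Note that all nonzero elements $1-ax^p$ have classes in $\Nc(F,a)$.

Suppose first that $\Gamma_v$ is dense in $\R$. The values $v(ax^p)$
include infinitely many numbers in $(0,c)$. So two elements $1-ax^p$ and
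$1-ay^p$ with $0<v(ax^p)<v(ay^p)<c$ have the same class. Applying
\eqref{eq:pth} to their quotient shows that $-a$ is a $p$th power times a
principal unit. The same holds for $-1$, so we may assume $a\in U^\gamma$
with $0<\gamma<c$.

By \eqref{eq:levels}, for $c-\gamma<\delta<c$ the image of $U^\delta$ in
$V_F$ lies in the finite group $\Nc(F,a)$. Choose $\delta<\delta'$ in this
interval with the same image, and let $\mu=(\delta+\delta')/2$. Every
class in $V_F$ has a representative $z$ with $\delta\le v(z)\le\mu$. There
is a $p$th power $1+z'\in(1+z)U^{\delta'}$, and then $z\in
z'U^{\delta'-\mu}$. Applying \eqref{eq:pth} to $z'$, we find one number
$\eta>0$ with $F^\times=F^{\times p}U^\eta$. By \eqref{eq:levels} and
induction, $k_2F=\{U^{m\eta},U^\eta\}$ for all $m\ge1$. Hence $k_2F=0$.
So $V_F=\Nc(F,a)$ is finite, and $G_F(p)$ is free by (F2).

Now let $\Gamma_v=\Z$, so that $c=p\,v(1-\xi_p)$ is a multiple of $p$.
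Suppose that $\kappa_v$ is infinite. If $0<j<c$ and $p\nmid j$, then by
\eqref{eq:pth} elements of $U^j$ which are distinct in
$U^j/U^{j+1}\cong\kappa_v$ are distinct in $V_F$. We may replace $a$ by a
power prime to $p$ and multiply it by a $p$th power. This leaves four
cases, and in each of them $\Nc(F,a)$ is infinite, a contradiction.
\begin{enumerate}
\item If $v(a)=1$, the elements $1-ax^p$ with $v(x)=0$ have infinitely
many images in $U^1/U^2$.
\item If $a$ is a unit whose residue is not a $p$th power, the residues
$1-\bar a\bar x^p$, $\bar x\in\kappa_v$, are distinct modulo
$\kappa_v^{\times p}$.
\item If $a\in U^1\setminus U^2$, consider $N(1-y+y\sqrt[p]{a})$ with
$v(y)\ge0$. For $p=2$ this is $1-2y+y^2(1-a)$. For $p>2$ it is congruent
to $1+y^p(a-1)$ modulo $p$, and $v(p)\ge2$. In both cases its image in
$U^1/U^2$ is a nonconstant polynomial in $\bar y$.
\item If $a\in U^2$, then $\{a,U^{c-1}\}=0$ by \eqref{eq:levels}.\qedhere
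\end{enumerate}
\end{proof}

\subsection{Independent localities}\

For a finite set $\Sigma$ of localities on a field $L$, let $V_{L,\Sigma}$
be the kernel of $V_L\to\bigoplus_{v\in\Sigma}V_{L_v}$.

\begin{lemma}\label{le:approx}
Let $\Sigma$ be a finite set of pairwise independent localities on a field
$L$ containing $\xi_p$. For $n\ge1$, the map
$k_nL\to\bigoplus_{v\in\Sigma}k_nL_v$ is onto, with kernel
$V_{L,\Sigma}\cdot k_{n-1}L$.
\end{lemma}

\begin{proof}
Each map $L^\times\to V_{L_v}$ is onto and locally constant for $v$, so
the case $n=1$ follows from (F1). The quotient of $k_*L$ by the ideal
generated by $V_{L,\Sigma}$ is therefore the tensor algebra of $\bigoplus
V_{L_v}$ modulo the images of the tensors $x\otimes(1-x)$. It suffices to
show that these images include all pure tensors in $V_{L_v}\otimes
V_{L_w}$ for $v\ne w$, and all Steinberg relations of each $L_v$.

The first kind is obtained by choosing $x$ as in Step~5 above. For the
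second, let $y\in L_v\setminus\{0,1\}$. There is $x\in L$ such that $x/y$
and $(1-x)/(1-y)$ lie in $L_v^{\times p}$. If $v$ is archimedean or of
rank one, this follows from density. If $v$ is tame, we may assume by
symmetry that $v(1-y)\le v(y)$, and any $x\in L$ with $v(x-y)>v(y)$ will
do. The condition on $x$ is open for $v$. By (F1) we may also take $x$
close to a small nonzero $p$th power at all the other localities.
\end{proof}

\begin{lemma}\label{le:choose}
Let $K/F$ be cyclic of degree $1$ or $p$, and let $U\subset K^\times$ be a
neighbourhood of $1$ in the join of finitely many V-topologies on $K$.
There is a finite set $\Sigma$ of pairwise independent localities on $F$
such that the set $\Sigma_K$ of all their extensions to $K$ is pairwise
independent, and every class in $V_{K,\Sigma_K}$ has a representative in
$U$.
\end{lemma}

\begin{proof}
We may assume $U=\bigcap U_i$, where $1\in U_i$, the set $U_i$ is
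$\tau_i$-open, and the $\tau_i$ are distinct. By (F1), each $\tau_i$
restricts to a V-topology on $F$. For each topology $\tau$ so obtained we
choose one locality $v$ defining it.

If $\tau$ comes from an archimedean absolute value or a valuation of rank
one, take that for $v$. Its extensions to $K$ are pairwise independent,
and each $\tau_i$ above $\tau$ is defined by one of them, say $w_i$.

Otherwise the valuations defining $\tau$, or a $\tau_i$ above it, have no
coarsening of rank one. The maximal ideals of their nontrivial coarsenings
then form a basis of neighbourhoods of $0$. So we may take $v$ tame and so
coarse that each $\tau_i$ above $\tau$ is defined by an extension $w_i$ of
$v$ with $1+\mf_{w_i}\subset U_i$. These properties persist under
nontrivial coarsening. If two distinct extensions of $v$ are dependent,
they have a common nontrivial coarsening, and it is invariant under
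$\Gal(K/F)$. In this case we replace $v$ by the restriction of that
coarsening, which has only one extension.

Now let $x\in K^\times$ be a $p$th power in each $K_{w_i}$. The set of
$y\in K^\times$ with $x/y^p\in U_i$ is $\tau_i$-open. It is nonempty, by
density in the first case and because $x\in K^{\times p}(1+\mf_{w_i})$ in
the second. By (F1), some $y$ satisfies $x/y^p\in U$.
\end{proof}

\section{Proof of the Theorems}

\subsection{A local-global principle}\

\begin{lemma}\label{le:zero}
If $e(F,a)=0$, then $V_F^+=0$.
\end{lemma}

\begin{proof}
If $a\in F^{\times p}$, then $V_F=0$. Otherwise, since $-a\in\Nc(F,a)=0$,
we have $p=2$ and $a\in-F^{\times2}$. Sums of two squares are then squares.
Elements of $V_F^+$ are totally positive, hence sums of squares, hence
trivial.
\end{proof}

\begin{proposition}\label{pr:lg}
Let $e(F,a)$ be finite. There is a finite set $\Sigma$ of pairwise
independent localities on $F$, with $e(F_v,a)\ge1$ for each $v\in\Sigma$,
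such that $W=V_{F,\Sigma}\cap\Nc(F,a)$ has the following properties.
\begin{enumerate}
\item The sequence $0\to W\to\Nc(F,a)\to\bigoplus_{v\in\Sigma}
\Nc(F_v,a)\to0$ is exact.
\item $\{W,F^\times\}=0$.
\item $V_{F,\Sigma}\cap V_F^+=W$.
\end{enumerate}
\end{proposition}

\begin{proof}
If $e(F_v,a)=0$, then $V_F^+$ has trivial image in $V_{F_v}$ by
Lemma~\ref{le:zero}. Removing such $v$ from $\Sigma$ changes neither $W$
nor (1)--(3). So we may ignore the condition $e(F_v,a)\geq1$.

If $a\in F^{\times p}$, apply Proposition~\ref{pr:uniform} with
$A=F^{\times p}$, and then Lemma~\ref{le:choose} with $K=F$. This gives
(2). Property (1) follows from Lemma~\ref{le:approx}, and (3) is trivial.

Now let $K=F(\alpha)$ have degree $p$, where $\alpha^p=a$, and let
$\sigma$ generate $\Gal(K/F)$. Put $A=F^\times K^{\times p}$ and
$Q=K^\times/A$. By Hilbert's Theorem 90, the norm embeds $Q/(\sigma-1)Q$
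in $\Nc(F,a)$. Since $(\sigma-1)^p$ kills $Q$, we get $\dim Q\le
p\,e(F,a)$. So Proposition~\ref{pr:uniform} applies to $K$ and $A$. The
group $\{A,A\}=\res k_2F$ is killed by $N$. Choosing $\Sigma$ by
Lemma~\ref{le:choose}, we obtain
\begin{equation}\label{eq:key}
 N\{x,y\}=0\qquad\text{for all }x\in V_{K,\Sigma_K},\ y\in K^\times.
\end{equation}
For $v\in\Sigma$ put $K_v=K\otimes_FF_v=\prod_{w|v}K_w$. The classes of
norms from $K_v$ form $\Nc(F_v,a)$. So (1) follows from
Lemma~\ref{le:approx} for $K$.

To prove (2), represent a class of $W$ by $z=N(x)$. For each $v\in\Sigma$
we have $z=y_v^p$ with $y_v\in F_v^\times$. By Hilbert's Theorem 90 for
the cyclic \'etale algebra $K_v$, we can write $x=y_v\,\sigma(t_v)/t_v$
with $t_v\in K_v^\times$. By Lemma~\ref{le:approx}, there are $y\in
F^\times$ and $t\in K^\times$ which agree with all $y_v$ and $t_v$ modulo
$p$th powers. The class of $x'=xt/(y\,\sigma(t))$ lies in
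$V_{K,\Sigma_K}$, and $N(x')=z/y^p$. For $f\in F^\times$, the projection
formula and \eqref{eq:key} give $\{z,f\}=N\{x',f\}=0$.

To prove (3), we must show that each $z\in V_{F,\Sigma}\cap V_F^+$
satisfies $\{a,z\}=0$. The image of $z$ in $V_K$ lies in $V_{K,\Sigma_K}$.
If $p>2$, then $\{z,a\}=N\{z,\alpha\}=0$ by \eqref{eq:key}.

Let $p=2$. We claim that if $n\ge2$, and $\beta\in k_nF$ is killed by
$\{a\}$ and vanishes over every $F_v$ with $v\in\Sigma$, then $\beta=0$.
By (F3) write $\beta=N(\gamma)$. The image of $\gamma$ in
$\bigoplus_{w|v}k_nK_w$ has norm zero, so it comes from $k_nF_v$; this is
(F3) if $K_v$ is a field, and is clear otherwise. By
Lemma~\ref{le:approx} for $F$, we may change $\gamma$ by an element of
$\res k_nF$ so that it vanishes over every $K_w$. By
Lemma~\ref{le:approx} for $K$ and (F3),
\[
 \gamma\in V_{K,\Sigma_K}\cdot k_1K\cdot\res k_{n-2}F.
\]
So $\beta=0$ by \eqref{eq:key} and the projection formula.

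The symbol $\{a,z\}$ vanishes over every real closure. Hence
$\{a\}^{m+1}\{z\}=\{-1\}^m\{a,z\}=0$ for some $m$, by (F3). Applying the
claim to $\{a\}^j\{z\}$ for $j=m,\dots,1$ in turn gives $\{a,z\}=0$.
\end{proof}

\subsection{Decomposing $G_F(p)$}\

\begin{proposition}\label{pr:free}
Let $e(F,a)$ be finite and let $a$ be positive at every ordering. With
$\Sigma$ and $W$ as in Proposition~\ref{pr:lg}, the group $G_F(p)$ is the
free product of the groups $G_{F_v}(p)$, $v\in\Sigma$, and a free pro-$p$
group of rank $\dim W$.

Suppose in addition that $F$ has no nontrivial tame $p$-henselian
valuation. Then $e(F_v,a)<e(F,a)$ for each tame $v\in\Sigma$. Moreover,
$G_F(p)$ is a nontrivial free product, or is procyclic, or is isomorphic
to $G_E(p)$ for a finite extension $E/\Q_p(\xi_p)$.
\end{proposition}

\begin{proof}
Here $V_F^+=V_F$, so $V_{F,\Sigma}=W$. By Lemma~\ref{le:approx} and
Proposition~\ref{pr:lg}(2), the map $k_2F\to\bigoplus k_2F_v$ is an
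isomorphism. Let $\Phi$ be free of rank $\dim W$, and choose $\Phi\to
G_F(p)$ so that the induced map $W\to H^1(\Phi)$ is bijective. The
resulting map from the free product to $G_F(p)$ is bijective on $H^1$ and
on $H^2$. It is an isomorphism by (F2).

Suppose that $v\in\Sigma$ is tame and $e(F_v,a)=e(F,a)$.
Proposition~\ref{pr:lg}(1) gives $\Sigma=\{v\}$ and $W=0$. So $V_F\to
V_{F_v}$ is injective and $v$ is $p$-henselian, which is excluded by the
additional hypothesis. Consequently, if the product has only one
nontrivial factor, then that factor is free, or belongs to an archimedean
locality, or is described by Lemma~\ref{le:wild}. The last assertion
follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Elementary pairs have finite $e$. In (E1) the group $V_F$ is finite, the
rules (E2) and (E3) are covered by Lemma~\ref{le:tame}, and in (E4) the
number $e(F,a)$ is the rank of $\Phi$ plus $\sum e(F_{v_i},a)$, by (F2).

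For the converse we use induction on $e(F,a)$. Let $v$ be a finest tame
$p$-henselian valuation. If $a$ is ramified, then (E2) applies. Otherwise
Lemma~\ref{le:tame} shows that $e(\kappa_v,\bar a)\le e(F,a)$, and that
$\Gamma_v/p\Gamma_v$ is finite in the split case. Every ordering of
$\kappa_v$ lifts to $F$ by the Baer--Krull theorem, so $\bar a$ is totally
positive. By (E3) we may therefore replace $F$ by $\kappa_v$, and assume
that $F$ has no nontrivial tame $p$-henselian valuation.

Apply Proposition~\ref{pr:free}, and let $u\in\Sigma$. If $u$ is tame,
then $(F_u,a)$ is elementary by induction. If $u$ is archimedean, then
$F_u$ is real closed, since $e(F_u,a)\geq1$. In the remaining case
$(F_u,a)$ is elementary by Lemma~\ref{le:wild}, using (E1) or (E4) with
$r=0$. Hence $(F,a)$ is elementary by (E4).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{co:group}]
Let $v$ be a finest tame $p$-henselian valuation. If $I_v\ne1$, we are
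done. Otherwise $G_F(p)\cong G_{\kappa_v}(p)$, and we apply
Proposition~\ref{pr:free} to $(\kappa_v,\bar a)$.
\end{proof}

\subsection{Finding the valuations}\

\begin{proof}[Proof of Theorem~\ref{th:val}]
By Lemma~\ref{le:tame}, the group $H_S\cap\Nc(F,a)$ has finite index in
$\Nc(F,a)$. So if $H_S$ is finite, then $e=e(F,a)$ is finite.

Conversely, let $e$ be finite. If $e=0$, take $S=\emptyset$ and use
Lemma~\ref{le:zero}. For $e\ge1$ we find, by induction on $e$, a set $S$
with $1\le|S|\le e$ and $H_S$ finite. The trivial valuation is allowed in
$S$; it imposes no condition. We shall use the following consequence of
the Baer--Krull theorem. If $a$ is inert at $v$, then a class in $V_F^+$
with value in $p\Gamma_v$ has its residue in $V_{\kappa_v}^+$.

Consider the tame valuations $v$ such that
\begin{equation}\label{eq:zorn}
 a\text{ is not split at }v,\quad\text{and}\quad
 V_F^+\to V_{F_v}\text{ is injective}.
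\end{equation}
The trivial valuation is one of them. Both conditions say that certain
elements lie outside $F^{\times p}(1+\mf_v)$, so Zorn's lemma gives a
finest such $v$. If $a$ is ramified at $v$, take $S=\{v\}$.

Otherwise put $\kappa=\kappa_v$ and $b=\bar a$. Norms from
$\kappa(\sqrt[p]{b})$ lift to norms from $K$, so $e(\kappa,b)\le e$. Apply
Proposition~\ref{pr:lg} to $(\kappa,b)$ to obtain $\Sigma$ and $W$. Let
$\Sigma'$ consist of the tame $u\in\Sigma$ at which $b$ is not split. For
$u\in\Sigma\setminus\Sigma'$ the group $V_{\kappa_u}$ is finite. This is
clear if $u$ is archimedean or $b$ is split, and otherwise it follows from
Lemma~\ref{le:wild}.

For $u\in\Sigma'$ we have $e(\kappa_u,b)<e$. Indeed, equality would give
$\Sigma=\{u\}$ and $W=0$. Then $V_\kappa^+$ would inject into
$V_{\kappa_u}$, and the composite of $v$ and $u$ would be a strictly finer
valuation satisfying \eqref{eq:zorn}.

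For $u\in\Sigma'$ define a set $S_u$ of valuations of $F$ as follows. If
$b$ is ramified at $u$, it consists of the composite of $v$ and $u$. If
$b$ is inert, the residue pair $(\kappa',b')$ of $u$ has
$e(\kappa',b')=e(\kappa_u,b)$ by Lemma~\ref{le:tame}. Induction gives a
set $S'$ for $(\kappa',b')$, and $S_u$ consists of the composites of $v$,
$u$ and the members of $S'$. Put $S=\bigcup S_u$, or $S=\{v\}$ if
$\Sigma'$ is empty. Then $a$ is not split at any member of $S$, and
$1\le|S|\le e$ by Proposition~\ref{pr:lg}(1).

Each $x\in H_S$ has $v(x)\in p\Gamma_v$, and by \eqref{eq:zorn} it is
determined by its residue $\bar x\in V_\kappa^+$. For each $u\in\Sigma$
there are only finitely many possibilities for the image of $\bar x$ in
$V_{\kappa_u}$. This is clear for $u\notin\Sigma'$. If $b$ is ramified at
$u\in\Sigma'$, the image is trivial. If $b$ is inert, the image lies in
the finite group $H_{S'}\subset V_{\kappa'}$. Finally, the map
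$V_\kappa^+\to\bigoplus_{u\in\Sigma}V_{\kappa_u}$ has the finite kernel
$W$. Hence $H_S$ is finite.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{co:d}]
Take $S$ as in Theorem~\ref{th:val}, omitting the trivial valuation. If
only finitely many orderings fail to extend and all $V_{F_v}$, $v\in S$,
are finite, then $H_S$ has finite index in $V_F$. So $V_F$ is finite,
contrary to the hypothesis on $d$. In particular, the valuation in the
corollary can be taken to be nontrivial.
\end{proof}

\subsection{Finitely generated normal subgroups}\

If a field has two independent nontrivial tame $p$-henselian valuations,
then by (F1) each of its elements is a $p$th power. We use this twice
below.

\begin{proof}[Proof of Theorem~\ref{th:normal}(1)]
Replacing $F$ by $\kappa_v$, we assume that $F$ has no nontrivial tame
$p$-henselian valuation. Suppose that $M\neq1$ is a finitely generated
closed normal subgroup of infinite index in $G=G_F(p)$.

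If $p=2$, we may assume that $M$ fixes $\sqrt{-1}$, by passing to a
subgroup of index at most $2$. This subgroup is nontrivial. For otherwise
$M$ has order $2$, and its fixed field is euclidean \cite{B}. That field
has no nontrivial automorphism over $F$, and so $M=G$.

Put $n=\dim H^1(M)$. Choose an open normal subgroup $G_0\supset M$ of $G$,
fixing $\sqrt{-1}$ if $p=2$, such that $H^1(G_0)\to H^1(M)$ is onto. Let
$F_0$ be its fixed field. Choose $a\in F_0^\times$ whose Kummer class
$(a)$ is nonzero on $M$.

Let $G_1$ be open in $G_0$ and contain $M$, and let $F_1$ be its fixed
field. Then $G_1$ acts trivially on $H^1(M)$. For $0\ne z\in H^1(G_1/M)$,
the Hochschild--Serre spectral sequence sends $z\cup(a)$ to
\[
 \pm z\otimes(a)|_M\ne0\quad\text{in}\quad
 H^1(G_1/M,H^1(M))=H^1(G_1/M)\otimes H^1(M).
\]
So $\Nc(F_1,a)$ meets $H^1(G_1/M)$ trivially, and
\begin{equation}\label{eq:bound}
 e(F_1,a)\le n.
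\end{equation}

The field $F_0$ has no nontrivial tame $p$-henselian valuation. Indeed,
the conjugates over $F$ of such a valuation would be pairwise dependent.
Their finest common coarsening $w$ would be nontrivial, Galois invariant,
tame and $p$-henselian. Each element of $F\cap(1+\mf_w)$ has a unique
$p$th root in $1+\mf_w$, and by invariance this root lies in $F$. So
$w|_F$ would be $p$-henselian.

We can now apply Proposition~\ref{pr:free} to $(F_0,a)$. The group $G_0$
is torsion-free \cite{B}. It is not procyclic, since $M$ is nontrivial of
infinite index. So it is a free product of two infinite groups, or it is
the group of a finite extension of $\Q_p(\xi_p)$. Put $q=(G_0:G_1)$.

In the first case, by the Kurosh theorem \cite[(4.2.1)]{NSW}, $G_1$ is a
free product of some number $r$ of infinite groups and a free group of
rank $q+1-r$. It thus has $q+1$ nontrivial free factors. Since
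$(a)\cup(a)=0$, each contributes at least $1$ to $e(F_1,a)$. In the second
case $\dim H^1(G_1)\ge q+2$ and $\dim H^2(G_1)=1$. In both cases
$e(F_1,a)\ge q+1$. As $q$ can be arbitrarily large, this contradicts
\eqref{eq:bound}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:normal}(2)]
Let $P$ be a Sylow $p$-subgroup of $G_L$. By Koenigsmann's theorem
\cite{K2}, \cite[Theorem~5.4.3]{EP}, the required valuation exists if $P$
has a nontrivial abelian closed normal subgroup and is not isomorphic to
$\Z_p$, $\Z/2$ or $\Z_2\rtimes\Z/2$. These three groups are excluded,
because $P\cap M$ is nontrivial and $Q=P/(P\cap M)$ is infinite. So we may
assume that $P\cap M$ is nonabelian, and it remains to find a nontrivial
abelian closed normal subgroup of $P$.

Choose open characteristic subgroups $M_0\supset M_1\supset\cdots$ of $M$
with trivial intersection. Let $F_j$ be the fixed field of $PM_j$. The
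degrees $[F_{j+1}:F_j]$ are finite and prime to $p$, and $F_\infty=\bigcup
F_j$ is the fixed field of $P$. Thus $P$ is the inverse limit of its
quotients $G_{F_j}(p)$. The kernel $\bar M_j$ of $G_{F_j}(p)\to Q$ is a
quotient of the open subgroup $(P\cap M)M_j$ of $M$, so it is finitely
generated. After dropping finitely many terms, every $F_j$ contains
$\xi_p$ and every $\bar M_j$ is nonabelian.

Let $v_j$ be a finest tame $p$-henselian valuation of $F_j$. By part (1),
the image of $\bar M_j$ in $G_{\kappa_{v_j}}(p)$ is nontrivial and open.
Hence $V_{\kappa_{v_j}}\ne0$, and $I_{v_j}$ has open image in $Q$.

The restriction of $v_{j+1}$ to $F_j$ is $p$-henselian, because the degree
is prime to $p$. It is comparable with $v_j$. Otherwise the two would
induce independent tame $p$-henselian valuations on the residue field of
their finest common coarsening, forcing $V_{\kappa_{v_j}}=0$. Since $v_j$
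is finest, the restriction is a coarsening of $v_j$. The union of the
valuation rings of the $v_j$ is therefore the ring of a tame $p$-henselian
valuation $v_\infty$ of $F_\infty$. It is henselian, because $P$ is a
pro-$p$ group.

Let $u_j$ and $u$ be the restrictions of $v_j$ and $v_\infty$ to $F_0$,
and put $\Gamma=\Gamma_{v_0}$. Their value groups are $\Gamma/\Delta_j$
and $\Gamma/\bigcup\Delta_j$, for an increasing chain of convex subgroups
$\Delta_j$. The group $I_{u_j}$ contains the image of $I_{v_j}$, so it has
open image in $Q$. Hence $I_{u_j}\ne1$, and the image of $I_{v_0}\cap\bar
M_0$ has finite index in
\[
 I_{v_0}/I_{u_j}\cong\Hom(\Delta_j,\Z_p).
\]
The group $I_{v_0}\cap\bar M_0$ has finite rank, by Lemma~\ref{le:tame}
applied to the fixed field of $\bar M_0$. So the spaces
$\Delta_j/p\Delta_j$ form an increasing chain of proper subspaces of
$\Gamma/p\Gamma$ of bounded dimension. The chain stabilizes, and therefore
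$\Gamma_u\ne p\Gamma_u$.

Extend $v_\infty$ to the separable closure. Its decomposition group over
$F_0$ contains $P$ as a Sylow $p$-subgroup. So $P$ meets the inertia group
over $F_0$ in a Sylow $p$-subgroup of the latter. This intersection is
normal in $P$ and isomorphic to the nonzero abelian group
$\Hom(\Gamma_u,\Z_p)$.
\end{proof}

\begin{remark*}
The results also apply to larger Galois groups. Let $L/F$ be a nontrivial
finite Galois $p$-extension such that $V_L$ is the direct sum of a finite
module and a trivial module. The cokernel of $V_F\to V_L^{\Gal(L/F)}$
embeds in $H^2(\Gal(L/F))$, so $V_F\to V_L$ has finite cokernel. The same
then holds for each subextension $K/F$ of degree $p$. Hence its invariant
$e$ is finite, and Theorem~\ref{th:val} applies, as does
Theorem~\ref{th:main} if all orderings extend to $K$.
\end{remark*}

\section{Acknowledgements}

The problem treated here arises from the construction in \cite{MS2}. In
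addition to the ideas credited before Proposition~\ref{pr:rank}, the
device of passing to a finest tame valuation, and then treating residue
characteristic $p$ in rank one, appears for finitely generated groups in
\cite{P}.

\end{document}
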